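\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\sym}[1]{#1^{(\rm s)}}
\newcommand\PP{{\cal P}}
\newcommand\QQ{{\cal Q}}
\renewcommand\SS{{\cal S}}
\newcommand\FF{{\mathfrak F}}
\newcommand\AAA{{\mathfrak A}}
\newcommand\RR{{\mathbb R}}
\newcommand\Rat{{\mathbb Q}}
\newcommand\pu{\pi_{\rm u}}

\begin{document}
\title{Uniform Tur\'an density---classification\\ with infinitely many palettes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kr\'al', Ku\v cer\'ak, Lamaison and Tardos determined when there is a $3$-uniform hypergraph that is colorable by finitely many given palettes and not by finitely many others. An upper bound on the uniform Tur\'an density, however, amounts to colorability by infinitely many palettes. We extend their theorem to arbitrary families of required palettes, and we give a finite criterion when the uniform Tur\'an density is required to be at most $d<4/27$. Our proof avoids the regularity lemma and bounds the size of the hypergraph. For one required palette, the bound is optimal up to a logarithmic factor in the exponent.

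As an application, we determine all uniform Tur\'an densities in an interval. There is $\delta>0$ such that a number in $[4/27-\delta,4/27)$ is the uniform Tur\'an density of a single hypergraph if and only if it is algebraic and larger than all its other real conjugates. In particular, every rational number in this interval occurs.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Tur\'an problems ask which edge density forces a given subhypergraph. Erd\H os and S\'os~\cite{ErdS82} proposed a variant in which the host must be dense on all large sets of vertices. All hypergraphs in this paper are finite and $3$-uniform. The \emph{uniform Tur\'an density} $\pu(H)$ is the supremum of all $d$ such that, for every $\varepsilon>0$, there are arbitrarily large $H$-free hypergraphs in which every set containing at least an $\varepsilon$-fraction of the vertices has edge density at least $d$. The definition for a family of forbidden hypergraphs is analogous. The two original problems of Erd\H os and S\'os are now solved: $\pu(K_4^{(3)-})=1/4$~\cite{GleKV16,ReiRS18} and $\pu(K_4^{(3)})=1/2$~\cite{Buc26,KieKLLSW26}.

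The main tool in the area is the notion of a \emph{palette}, which is a pair $\PP=(C,T)$ formed by a finite non-empty set $C$ of \emph{colors} and a set $T\subseteq C^3$ of \emph{feasible triples}. A hypergraph is \emph{$\PP$-colorable} if its vertices can be ordered and their pairs colored so that, for every edge $u<v<w$, the colors of $uv$, $uw$ and $vw$ form a feasible triple. The \emph{Lagrangian} $L(\PP)$ is the maximum of
\[F_\PP(p)=\sum_{(x,y,z)\in T}p_xp_yp_z\]
over all probability distributions $p$ on $C$. We use two known results on palettes.

\begin{theorem}[Lamaison~\cite{Lam24}]
\label{thm:palette}
For every hypergraph $H$, $\pu(H)$ is the supremum of $L(\PP)$ over all palettes $\PP$ such that $H$ is not $\PP$-colorable.
\end{theorem}

\begin{theorem}[{Li and Liu~\cite[Theorem 1.2]{LiL26}}]
\label{thm:attain}
If a family of hypergraphs has uniform Tur\'an density $\alpha<4/27$, then there is a palette with Lagrangian $\alpha$ that colors no member of the family.
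\end{theorem}

Kr\'al', Ku\v cer\'ak, Lamaison and Tardos~\cite{KraKLT25} characterized, in terms of homomorphisms, when some hypergraph is colorable by each of $\PP_1,\ldots,\PP_r$ and by none of $\QQ_1,\ldots,\QQ_{r'}$ (see Theorem~\ref{thm:KKLT}). They deduced that $4/81$ is a uniform Tur\'an density. The case $r=1$ was found independently by King, Piga, Sales and Sch\"ulke~\cite{KinPSS25}, and Lin, Sun, Wang and Zhou~\cite{LinSWZ26} extended the characterization to higher uniformities. These results concern finitely many palettes, whereas $\pu(H)\le d$ says that $H$ is colorable by \emph{all} palettes with Lagrangian above $d$. This leads to the following question:

\emph{When is there a hypergraph that is colorable by every palette of a given, possibly infinite, family and by none of $\QQ_1,\ldots,\QQ_{r'}$, and how large must it be?}

We improve the theorem of~\cite{KraKLT25} in three ways.
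\begin{itemize}
\item Theorem~\ref{thm:infinite} gives a necessary and sufficient condition for every family of palettes.
\item Theorem~\ref{thm:density} gives a finite condition under the additional requirement $\pu(H)\le d$, where $d<4/27$. To each palette $\QQ$, we assign an explicit palette $\QQ^*$. A hypergraph with $\pu(H)\le d$ that is not $\QQ$-colorable exists if and only if $L(\QQ^*)\le d$. This fails for $d=4/27$.
\item Theorem~\ref{thm:finite} bounds the size of the hypergraph for $r$ palettes by a tower of $r+1$ exponentials. The proof in~\cite{KraKLT25} uses the regularity lemma and yields a tower whose height grows with the palettes even for $r=1$. For $r=1$, with $c$ colors in $\PP_1$ and $m$ colors in $\QQ_1$, our bound is $2^{O(cm\log 2cm)}$, and $2^{\Omega(cm)}$ vertices can be necessary.
\end{itemize}

Our application concerns the possible values of $\pu$. Every Lagrangian of a palette is the uniform Tur\'an density of a finite family~\cite{KinPSS25}. The values for finite families are dense in an interval~\cite{LiuP26}, and those for infinite families contain an interval~\cite{LiLP26}. For single hypergraphs, several infinite sequences of values are known~\cite{Lam24,LinSWZ26}, and so are values of arbitrarily large algebraic degree (a result of Lamaison and Wu reported in~\cite{KraKLT25}). To our knowledge, these values were not known to be dense anywhere. Theorem~\ref{thm:interval} determines all of them in an interval $[4/27-\delta,4/27)$. It also shows that, in this interval, single hypergraphs attain every value that families attain.

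The paper is organized as follows. Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:Ramsey} contains the Ramsey type arguments. Sections~\ref{sec:finite} and~\ref{sec:infinite} treat finitely and infinitely many palettes, respectively. The application is in Section~\ref{sec:example}, and Section~\ref{sec:concl} discusses the limits of our results.

\section{Preliminaries}
\label{sec:prelim}

A \emph{homomorphism} of palettes is a map between their colors that preserves feasible triples; we write $\PP\to\QQ$ if one exists. The palette $\inv(\QQ)$ is obtained by reversing all triples of $\QQ$, and it colors the same hypergraphs as $\QQ$. We write $\PP\Rightarrow\QQ$ if $\PP\to\QQ$ or $\PP\to\inv(\QQ)$. In this case, every $\PP$-colorable hypergraph is $\QQ$-colorable and $L(\PP)\le L(\QQ)$. The colors of a \emph{product} of palettes are tuples of colors, and a triple is feasible if it is feasible in every coordinate. A hypergraph is colorable by a product in a given vertex order if and only if it is colorable by every factor in that order. Infinite products are the only infinite palettes that we use.

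The \emph{symmetrization} $\sym{\PP}$ of $\PP=(C,T)$, introduced in~\cite{KraKLT25}, has the color set $C\times\{+,-\}$. Its triples arise as follows. Take three vertices with two linear orders, and color their pairs so that the colors read in the first order form a triple of $T$. Give each pair the sign $+$ if the orders agree on it and $-$ otherwise, and read the signed colors in the second order. Clearly $\PP\to\sym{\PP}$, and a $\PP$-colorable hypergraph is $\sym{\PP}$-colorable in every vertex order. For palettes $\PP_1,\ldots,\PP_r$, we set
\[\Pi_q=\PP_q\times\prod_{i\ne q}\sym{\PP_i}.\]
We state the known classification for comparison; it is a special case of Theorem~\ref{thm:infinite}.

\begin{theorem}[\cite{KraKLT25}]
\label{thm:KKLT}
There is a hypergraph colorable by each of $\PP_1,\ldots,\PP_r$ and by none of $\QQ_1,\ldots,\QQ_{r'}$ if and only if $\Pi_q\not\Rightarrow\QQ_j$ for all $q$ and $j$.
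\end{theorem}

Let $\SS$ be the palette whose colors are the six ordered pairs $ij$ of distinct elements of $\{1,2,3\}$ and whose triples are $(ij,ik,jk)$ for $\{i,j,k\}=\{1,2,3\}$. It is the symmetrization of a single triple of distinct colors. Hence $\SS\to\sym{\PP}$ whenever $\PP$ has a feasible triple. Also, $\inv(\SS)$ is isomorphic to $\SS$.

The next definition is the analogue of the exponential graph (see~\cite{ElZS85}). The colors of $\QQ^*$ are the functions $f=(f_{ij})$ from the colors of $\SS$ to the colors of $\QQ$. The \emph{sheets} of a triple $(f,g,h)$ are the six triples $(f_{ij},g_{ik},h_{jk})$, and $(f,g,h)$ is feasible if all its sheets are feasible in $\QQ$. Every coordinate of $f$, $g$ and $h$ appears in exactly one sheet. The constant functions form a copy of $\QQ$ in $\QQ^*$. Moreover, $\PP\times\SS\to\QQ$ if and only if $\PP\to\QQ^*$, and so
\begin{equation}
\label{eq:exp}
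\PP\times\SS\Rightarrow\QQ\quad\mbox{if and only if}\quad\PP\Rightarrow\QQ^*.
\end{equation}

We need two standard facts on Lagrangians. First, if $p$ maximizes $F_\PP$, then $\partial_xF_\PP(p)\le3L(\PP)$ for all colors $x$, with equality on the support of $p$. The second is the Motzkin--Straus Theorem~\cite{MotS65}. Suppose that a graph has clique number at most $\omega$ and non-negative vertex weights $p_x$ with sum $W$. Then the sum of $p_xp_y$ over ordered pairs of non-adjacent (possibly equal) vertices is at least $W^2/\omega$.

Finally, $\exp_h$ is the $h$-fold iterate of $x\mapsto2^x$. Implicit constants are absolute unless stated otherwise.

\section{Ramsey type results}
\label{sec:Ramsey}

In this section and the next, fix palettes $\PP_i=(C_i,T_i)$, $i\in[r]$, and $\QQ=(C_0,T_0)$. Let $C=C_1\times\cdots\times C_r$, $c=|C|$ and $m=|C_0|$. Consider three points equipped with $r$ linear orders. A coloring of their pairs by $C$ is \emph{consistent} if, for every $i$, the $i$-th components of the colors read in the $i$-th order form a triple of $T_i$.

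Two points of the grid $[R]^r$ are \emph{separated} if they differ in all coordinates. Three pairwise separated points receive $r$ orders from the coordinates. A \emph{good labeling} of $[R]^r$ is a linear order $\prec$ on $[R]^r$ together with a function $g_e:C\to C_0$ for every separated pair $e$, subject to the following condition. If $a\prec a'\prec a''$ are pairwise separated and the colors $x,y,z$ on $aa',aa'',a'a''$ are consistent, then
\[(g_{aa'}(x),g_{aa''}(y),g_{a'a''}(z))\in T_0.\]
Reversing $\prec$ turns a good labeling for $\QQ$ into one for $\inv(\QQ)$.

The first lemma follows the use of product Ramsey theory in~\cite{KraKLT25}. The order $\prec$ is handled by the ultrafilter proof of Arrow's Theorem~\cite{KirS72}.

\begin{lemma}
\label{lm:grid}
There is $R\le\exp_{r+1}(O(2^rc\log2m))$ such that if $[R]^r$ has a good labeling, then $\Pi_q\Rightarrow\QQ$ for some $q$.
\end{lemma}

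\begin{proof}
A \emph{box} is a product of $r$ two-element sets. Suppose that the boxes of $[R]^r$ are colored with $\ell\ge16$ colors and that $R$ is the $r$-fold iterate of $x\mapsto2^{x^2}$ at $\ell$, so $R\le\exp_r(4\ell^2)$. Then there are three-element sets $J_1,\ldots,J_r$ such that all boxes in $J=J_1\times\cdots\times J_r$ have the same color. Indeed, for each box in the last $r-1$ coordinates, the induced coloring of the pairs of the first $3\cdot\ell!$ values of the first coordinate has a monochromatic triangle. Recolor the box with this triangle and its color. This uses at most $\ell(3\cdot\ell!)^3\le2^{\ell^2}$ colors, and induction applies.

For $A\subseteq[r]$, every box has a unique pair $(a,a')$ of opposite corners of \emph{type} $A$, meaning that $a_i<a'_i$ exactly for $i\in A$. Color the box by recording, for every $A$, the function $g_{aa'}$ and whether $a\prec a'$. There are at most $(2m^c)^{2^r}$ colors, which gives the bound on $R$. In the resulting set $J$, the function $g_{aa'}=g_A$ depends only on the type $A$, and $a\prec a'$ if and only if $A$ belongs to a certain family $\cal U$.

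The family $\cal U$ contains exactly one of any two complementary sets. Reversing $\prec$ if necessary, assume that $[r]\in\cal U$. If $A\cap B\subseteq D\subseteq A\cup B$, then $J$ contains points $a,a',a''$ such that $(a,a')$, $(a',a'')$ and $(a,a'')$ have types $A$, $B$ and $D$. So $A,B\in\cal U$ implies $D\in\cal U$. Hence $\cal U$ is an ultrafilter on $[r]$, i.e., ${\cal U}=\{A:q\in A\}$ for some $q$.

Map a color $x$ of $\Pi_q$ to $g_A(\hat x)$, where $\hat x\in C$ is obtained by deleting the signs and $A$ consists of $q$ and the coordinates with sign $+$. A feasible triple $(x,y,z)$ of $\Pi_q$ specifies $r$ orders of three points. Realize them by points $a,a',a''\in J$ that increase in the $q$-th coordinate. Then $a\prec a'\prec a''$, the types of the three pairs are given by the signs of $x,y,z$, and $\hat x,\hat y,\hat z$ are consistent. Thus the map is a homomorphism.
\end{proof}

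For one palette, it is wasteful to make the functions $g_e$ equal.

\begin{lemma}
\label{lm:line}
If $r=1$, then Lemma~\ref{lm:grid} holds with $R\le(2cm)^{O(cm)}$.
\end{lemma}

\begin{proof}
By the Erd\H os--Szekeres Theorem, and after possibly reversing $\prec$, we may assume that $\prec$ is the natural order on a set $W$ of at least $\sqrt R$ points. Suppose that $\PP_1\not\to\QQ$. For each pair $e$, choose $(x,y,z)\in T_1$ whose image $(x',y',z')$ under $g_e$ is not in $T_0$, and mark $e$ with these six colors.

While $|W|\ge2$, take the first point $a$ of $W$ and keep only the points $a'$ for which $aa'$ has the most frequent mark $(x,y,z,x',y',z')$. This divides $|W|$ by at most $2(cm)^3$. Any two remaining points $a'\prec a''$ satisfy $(x',y',g_{a'a''}(z))\in T_0$, and so $g_{a'a''}(z)\ne z'$. Thus some pair $e$ of $W$ satisfied $g_e(z)=z'$ before the step, and no pair does afterwards. Hence there are at most $cm$ steps, and $\sqrt R<2(2(cm)^3)^{cm}$.
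\end{proof}

\section{Finitely many palettes}
\label{sec:finite}

The next lemma replaces the regularity lemma, and its loss is only polynomial. The idea of obtaining near independence by revealing a random sample is known from the work of Tao~\cite{Tao07} and from correlation rounding~\cite{RagT12}.

\begin{lemma}
\label{lm:entropy}
If $[R]^r$ has no good labeling, then there is a hypergraph with at most $(2R^rcm)^{O(1)}$ vertices that is colorable by each of $\PP_1,\ldots,\PP_r$ and not by $\QQ$.
\end{lemma}

\begin{proof}
Let $K=R^r$, and let $V$ be a union of disjoint $n$-element sets $V_a$, $a\in[R]^r$. For each $i$, order $V$ by the $i$-th coordinate of $a$, breaking ties arbitrarily. For a coloring $\chi$ of the pairs of $V$ by $C$, let $H_\chi$ consist of all consistently colored triples. It is colorable by every $\PP_i$. Suppose that each $H_\chi$ is $\QQ$-colorable, and fix a witnessing order $\prec$ and coloring $\psi$ for each $\chi$. We construct a good labeling.

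Choose $\chi$ uniformly at random and set $X_e=(\chi(e),\psi(e))$. Independently, choose uniform vertices $v_a,w_a^1,w_a^2,\ldots\in V_a$ for every $a$. Write $X_{aa'}$ for $X_{v_av_{a'}}$. Let $Y_t$ consist of $\prec$ and the values $X_e$ for all pairs $e$ containing some $w_a^s$ with $s\le t$. Let $Z_t$ consist of $Y_t$, all $v_a$, and all $w_a^s$ with $s\le t$. We write $\mathsf H$ for entropy and $\mathsf I$ for mutual information.

The sum $\sum_{\{a,a'\}}\mathsf H(X_{aa'}\mid Z_t)$ lies in $[0,K^2\log cm]$, and each summand is non-increasing in $t$. So, given $t_0$, there is $t<t_0$ such that the sum drops by at most $\varepsilon=K^2\log(cm)/t_0$ from $t$ to $t+1$. For distinct $a,a',a''$, exchanging the roles of $v_a$ and $w_a^{t+1}$ shows that
\[\mathsf H(X_{a'a''}\mid Z_t,X_{aa'},X_{aa''})\ge\mathsf H(X_{a'a''}\mid Z_{t+1}).\]
Hence $\mathsf I(X_{a'a''};X_{aa'},X_{aa''}\mid Z_t)\le\varepsilon$, and likewise for the other two pairs. It follows that, conditioned on $Z_t$, the expected Kullback--Leibler divergence of the joint law of these three variables from the product of their laws is at most $2\varepsilon$.

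The $n^2$ values of $\chi$ between $V_a$ and $V_{a'}$ are independent. So, given the sampled vertices, their mutual informations with $Y_t$ sum to at most the entropy of $Y_t$, which is at most $Kn\log(Kn)+t_0K^2n\log cm$. Therefore the expected divergence of the conditional law of $\chi(v_av_{a'})$ from the uniform law is at most $(K\log(Kn)+t_0K^2\log cm)/n$.

Let $\eta=1/(2cm)$. We can choose $t_0$ and then $n$, both at most $(2Kcm)^{O(1)}$, so that the expected sum of all the above divergences is less than $\eta^6$. Condition on a value of $Z_t$ for which the sum is less than $\eta^6$. This fixes $\prec$ and the vertices $v_a$. By Pinsker's inequality, all the corresponding total variation distances are less than $\eta^3$.

For every separated pair $aa'$ and every $x\in C$, the event $\chi(v_av_{a'})=x$ now has probability at least $1/(2c)$. Choose $g_{aa'}(x)$ such that $X_{aa'}=(x,g_{aa'}(x))$ with probability at least $\eta$. Three such events on the pairs of a triangle have probability at least $\eta^3$ under the product law, so they can occur together. If the three colors from $C$ are consistent, then in such an outcome the triangle is an edge of $H_\chi$, and its $\psi$-colors read in the order $\prec$ form a triple of $T_0$. Hence the functions $g_{aa'}$ and the order of the vertices $v_a$ form a good labeling.
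\end{proof}

Lemmas~\ref{lm:grid}, \ref{lm:line} and~\ref{lm:entropy} yield the main result of this section.

\begin{theorem}
\label{thm:finite}
If $\Pi_q\not\Rightarrow\QQ$ for every $q\in[r]$, then there is a hypergraph with at most $\exp_{r+1}(O(2^rc\log2m))$ vertices that is colorable by each of $\PP_1,\ldots,\PP_r$ and not by $\QQ$. If $r=1$, then $(2cm)^{O(cm)}$ vertices suffice.
\end{theorem}

The bound for $r=1$ is optimal up to the logarithm in the exponent.

\begin{proposition}
\label{prop:lower}
For all $a,b\ge1$, there are palettes $\PP\not\Rightarrow\QQ$ with $a+3$ and $2b+4$ colors, respectively, such that every $\PP$-colorable hypergraph with at most $2^{ab}$ vertices is $\QQ$-colorable.
\end{proposition}

\begin{proof}
The palette $\PP$ has the colors $s,t,0,\ldots,a$ and the triples $(s,s,0)$, $(t,a,a)$ and $(i,i-1,i)$ for $i\in[a]$. The palette $\QQ$ has the colors $\sigma$, $\tau$ and $x_i$, where $x\in[b]\cup\{*\}$ and $i$ is taken modulo $2$. Its triples are $(\sigma,\sigma,*_0)$, all $(\tau,x_a,y_a)$ with $x,y\in[b]$, and all $(x_i,y_{i-1},z_i)$ except those with $y=*$ and $x=z\ne*$.

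A homomorphism to $\QQ$ must send $0$ to $*_0$ and, by induction, each $i$ to $*_i$. The triple $(t,a,a)$ then gives a contradiction. A homomorphism to $\inv(\QQ)$ must send $0$ to $\tau$, but $\tau$ is never a middle color. So $\PP\not\Rightarrow\QQ$.

Given a $\PP$-colored ordered hypergraph with at most $2^{ab}$ vertices, identify its vertices with binary strings in the lexicographic order, each made of $a$ blocks of length $b$. Suppose that two strings first differ in the $x$-th bit of the $k$-th block. Recolor their pair by the rules $s\mapsto\sigma$, $t\mapsto\tau$, $i\mapsto*_i$ for $i<k$, and $i\mapsto x_i$ for $i\ge k$. Only an edge $u<v<w$ colored $(i,i-1,i)$ with $uw$ recolored to $*_{i-1}$ could become infeasible. In this case, $u$, $v$ and $w$ agree in the first $i-1$ blocks. The pairs $uv$ and $vw$ cannot first differ at the same position, so their new colors are distinct or both $*_i$.
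\end{proof}

\section{Infinitely many palettes}
\label{sec:infinite}

For a family $\FF$ of palettes and $\AAA\subseteq\FF$, let
\[\Pi(\AAA)=\prod_{\PP\in\AAA}\PP\times\prod_{\PP\in\FF\setminus\AAA}\sym{\PP}.\]

\begin{theorem}
\label{thm:infinite}
Let $\FF$ be any non-empty family of palettes. There is a hypergraph colorable by every palette of $\FF$ and by none of $\QQ_1,\ldots,\QQ_{r'}$ if and only if $\FF$ can be partitioned into finitely many classes so that $\Pi(\AAA)\not\Rightarrow\QQ_j$ for every class $\AAA$ and every $j$.
\end{theorem}

Since $\Pi(\AAA)\to\Pi(\AAA')$ for $\AAA'\subseteq\AAA$, refining the partition preserves the condition. For finite $\FF$, we may thus use singletons, and we recover Theorem~\ref{thm:KKLT}.

\begin{proof}
Suppose that $H$ is such a hypergraph. Choose a witnessing order of $H$ for each $\PP\in\FF$, and group the palettes by this order. In the order of a class $\AAA$, the hypergraph $H$ is colorable by every factor of $\Pi(\AAA)$. Hence $\Pi(\AAA)\not\Rightarrow\QQ_j$.

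Conversely, consider a partition as in the statement. As the palettes $\QQ_j$ are finite, compactness gives for each class $\AAA$ a finite subpalette ${\cal E}_\AAA$ of $\Pi(\AAA)$ with ${\cal E}_\AAA\not\Rightarrow\QQ_j$ for all $j$. For $\PP\in\FF$, let $\PP'$ be the subpalette of $\PP$ induced by the colors that occur, with or without a sign, in the $\PP$-coordinate of some color of some ${\cal E}_\AAA$. Projection shows that ${\cal E}_\AAA\to\sym{(\PP')}$ for all $\PP\in\FF$, and that ${\cal E}_\AAA\to\PP'$ if $\PP\in\AAA$.

The palettes $\PP'$ have a bounded number of colors, so we can choose finitely many representatives $\PP_1,\ldots,\PP_r$ of their isomorphism types. For each $q$, some ${\cal E}_\AAA$ has a homomorphism to $\Pi_q$, and thus $\Pi_q\not\Rightarrow\QQ_j$. Apply Theorem~\ref{thm:finite} to each $\QQ_j$ and take the disjoint union of the resulting hypergraphs. It is colorable by every $\PP'$, hence by every $\PP\in\FF$, and by no $\QQ_j$.
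\end{proof}

By Theorem~\ref{thm:palette}, this covers the requirement $\pu(H)\le d$ for every $d$. We next show that below $4/27$ the infinite products can be replaced with the single palette $\SS$.

\begin{lemma}
\label{lm:S}
If $\pu(H)<4/27$, then $H$ is $\SS$-colorable in every vertex order.
\end{lemma}

\begin{proof}
The two palettes with the single triples $(x,x,z)$ and $(x,y,x)$ have Lagrangian $4/27$, so both color $H$. In the order witnessing the first coloring, call the first vertex of an edge its \emph{apex}. A pair colored $z$ never contains the apex of an edge through it. The earlier vertex of a pair colored $x$ is the apex of every edge through it. In the order witnessing the second coloring, direct the pairs colored $x$ forwards and those colored $y$ backwards. Every edge becomes a directed cycle.

Label the vertices of each edge $1,2,3$ along this cycle, starting at the apex. A pair directed from $u$ to $v$ gets the labels $12$ if $u$ is the apex, $31$ if $v$ is, and $23$ otherwise. These labels do not depend on the edge. In any vertex order, coloring each pair with the labels of its first and second vertex gives an $\SS$-coloring.
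\end{proof}

\begin{theorem}
\label{thm:density}
Let $0\le d<4/27$ and $r\ge0$. There is a hypergraph $H$ with $\pu(H)\le d$ that is colorable by each of $\PP_1,\ldots,\PP_r$ and by none of $\QQ_1,\ldots,\QQ_{r'}$ if and only if $L(\QQ_j^*)\le d$ and $\PP_i\not\Rightarrow\QQ_j^*$ for all $i$ and $j$. Moreover, no such $H$ is $\QQ_j^*$-colorable.
\end{theorem}

\begin{proof}
Suppose that $H$ exists. If $H$ were $\QQ_j^*$-colorable, then it would be $(\QQ_j^*\times\SS)$-colorable by Lemma~\ref{lm:S}, and so $\QQ_j$-colorable by~\eqref{eq:exp}. Hence it is not, which implies both conditions.

For the converse, taking disjoint unions allows us to consider a single palette $\QQ=\QQ_j$. Let $n$ be the number of colors of $\QQ^*$. Since $L(\QQ^*)<4/27$, no feasible triple of $\QQ^*$ repeats a color.

We claim that every palette $\PP$ with $L(\PP)>d$ has a subpalette ${\cal E}\not\Rightarrow\QQ^*$ with at most $(n+1)^2$ colors. Let $\PP'$ be induced by a minimal support of a maximizer of $F_\PP$. As in~\cite{FraR84}, any two colors of $\PP'$ lie in a common triple of $\PP'$. Indeed, otherwise $F_{\PP'}$ would be convex along the line that shifts weight between them, and the support could be reduced. If $\PP'$ has at most $n$ colors, take ${\cal E}=\PP'$, whose Lagrangian exceeds $L(\QQ^*)$. Otherwise, take $n+1$ colors of $\PP'$ together with a common triple for each two of them. Every map to the colors of $\QQ^*$ identifies two of these $n+1$ colors, so it creates a triple with a repeated color. This proves the claim.

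Now list $\PP_1,\ldots,\PP_r$ and, up to isomorphism, all palettes ${\cal E}\not\Rightarrow\QQ^*$ with at most $(n+1)^2$ colors. Every listed palette has a feasible triple. So, if $\PP$ is the $q$-th palette of the list, then $\PP\times\SS\to\Pi_q$, and~\eqref{eq:exp} gives $\Pi_q\not\Rightarrow\QQ$. Theorem~\ref{thm:finite} yields a hypergraph $H$ colorable by all listed palettes and not by $\QQ$. By the claim and Theorem~\ref{thm:palette}, $\pu(H)\le d$.
\end{proof}

\begin{corollary}
\label{cor:values}
A number $\alpha<4/27$ is the uniform Tur\'an density of a hypergraph if and only if $\alpha=L(\QQ^*)$ for some palette $\QQ$.
\end{corollary}

\begin{proof}
If $\alpha=L(\QQ^*)$, then Theorem~\ref{thm:density} gives a hypergraph $H$ with $\pu(H)\le\alpha$ that is not $\QQ^*$-colorable, so $\pu(H)=\alpha$. If $\pu(H)=\alpha$, take $\QQ$ from Theorem~\ref{thm:attain}. Then $\alpha=L(\QQ)\le L(\QQ^*)\le\alpha$ by Theorem~\ref{thm:density}.
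\end{proof}

For example, suppose that the colors of $\QQ$ are ordered and its triples are closed under coordinatewise minimum. Then $f\mapsto\min f$ is a homomorphism $\QQ^*\to\QQ$, and so $L(\QQ^*)=L(\QQ)$. The triples $123$, $124$, $125$, $345$ give the uniform Tur\'an density $(63+5\sqrt5)/1922$, which lies between $1/27$ and $4/81$.

\section{Application: all densities in an interval}
\label{sec:example}

Call a real algebraic number \emph{dominant} if it is larger than all its other real conjugates. We first show that every Lagrangian is dominant. We then construct, for every dominant $\alpha$ slightly below $4/27$, a palette with $L(\QQ^*)=L(\QQ)=\alpha$.

\begin{lemma}
\label{lm:dominant}
The Lagrangian of every palette is dominant.
\end{lemma}

\begin{proof}
Let $p$ be a maximizer with minimal support. Restrict the polynomial $F$ of the palette to the affine space of vectors with sum $1$ that vanish outside this support, and let $\alpha=F(p)$. Let $p'\ne p$ be a real critical point. The derivative of $s\mapsto F(p+s(p'-p))$ has the form $\lambda s(s-1)$. We have $\lambda\ge0$ because $p$ is a local maximum. If $\lambda=0$, then moving along the line would give a maximizer with smaller support. Hence $F(p')<\alpha$.

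Thus $p$ is the unique real critical point with the largest value. It is definable in the real field, so its coordinates are algebraic. Every real embedding of $\Rat(p)$ sends $p$ to a real critical point. In particular, the identity is the only real embedding that fixes $\alpha$. The other embeddings fixing $\alpha$ come in conjugate pairs, so $[\Rat(p):\Rat(\alpha)]$ is odd. Therefore every real embedding $\sigma$ of $\Rat(\alpha)$ extends to a real embedding of $\Rat(p)$, and $\sigma(\alpha)=F(\sigma(p))\le\alpha$.
\end{proof}

The next lemma is a local converse. For a matrix $\theta$, let $G_\theta(\pi)=\sum_{a,b}\theta_{ab}\pi_a^2\pi_b$ and $\Phi_\theta(\pi)=G_\theta(\pi)-\sum_a\pi_a^2$.

\begin{lemma}
\label{lm:algebraic}
For every dominant $\alpha$, there are $n$ and $K$ with the following property. Let $q$ and $\kappa\in(0,1/K)$ be rational with $|(q-\alpha)/\kappa-1/n|\le\sqrt\kappa$. Then there is a rational $n\times n$ matrix $\theta$ with $|\theta_{ab}|\le K\sqrt\kappa$ such that $\Phi_\theta$, restricted to $\sum\pi_a=1$, has a real critical point $\pi$ with $|\pi_a-1/n|\le\sqrt\kappa$ and $\Phi_\theta(\pi)=(\alpha-q)/\kappa$.
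\end{lemma}

\begin{proof}
In this proof, implicit constants depend on $\alpha$. Let $\sigma_1={\rm id},\ldots,\sigma_d$ be the complex embeddings of $\Rat(\alpha)$. Set $n=3^{d-1}$ and identify $[n]$ with $\{-1,0,1\}^{d-1}$, with coordinate functions $x_2,\ldots,x_d$. Let $v^1$ be the constant vector $1/n$. For a real embedding $\sigma_i$ with $i\ge2$, let $v^i$ be a real multiple of $x_i$. For conjugate embeddings $\sigma_i,\sigma_j$ with $i<j$, let $v^i$ be a complex multiple of $x_i+2\sqrt{-1}\,x_j$, and let $v^j$ be its conjugate. As $\alpha$ is dominant, the multiples can be chosen so that
\[\sum_av^i_a=0\quad\mbox{and}\quad\sum_a(v^i_a)^2=3(\alpha-\sigma_i(\alpha))\qquad\mbox{for }i\ge2.\]
The pointwise products $v^iv^j$, $i\le j$, form a basis of the polynomials of degree at most two in $x_2,\ldots,x_d$. So they are linearly independent vectors.

We claim that the complex linear map $\theta\mapsto(\nabla G_\theta(v^i))_{i\in[d]}$ is surjective. A functional $(\xi^i)_{i\in[d]}$ vanishing on its image satisfies
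\[\sum_i\bigl(2(\xi^iv^i)\otimes v^i+(v^i)^2\otimes\xi^i\bigr)=0.\]
The vectors $(v^i)^2$ are independent, so $\xi^i=\sum_jm_{ij}v^j$ for some numbers $m_{ij}$. After substitution, the coefficient of $(v^i)^2\otimes v^j$ is $m_{ij}$ for $j\ne i$ and $3m_{ii}$ for $j=i$. Hence all $\xi^i$ are zero, which proves the claim. Consequently, the map has a uniformly bounded right inverse when the $v^i$ are replaced with sufficiently close vectors.

Since $\Rat(\alpha)$ is dense in $\Rat(\alpha)\otimes\RR$, there is $\pi\in\Rat(\alpha)^n$ with sum $1$ such that $\pi$ is within $\sqrt\kappa$ of $v^1$, and $\sigma_i(\pi)$ is within $1$ of $v^1+v^i/\sqrt\kappa$ for $i\ge2$. Let
\[\beta=(\alpha-q)/\kappa\qquad\mbox{and}\qquad y=2\pi+\Bigl(3\beta+\sum_a\pi_a^2\Bigr)\mathbf 1.\]
Then $y=O(\sqrt\kappa)$. For $i\ge2$, the terms of order $1/\kappa$ in $\sigma_i(y)$ cancel, so $\sigma_i(y)=O(1/\sqrt\kappa)$. Consider the equations $\nabla G_\theta(\sigma_i(\pi))=\sigma_i(y)$, $i\in[d]$. For $i\ge2$, they can be written as $\nabla G_\theta(\sqrt\kappa\,\sigma_i(\pi))=\kappa\sigma_i(y)$, where $\sqrt\kappa\,\sigma_i(\pi)=v^i+O(\sqrt\kappa)$. Hence they have a solution $\theta=O(\sqrt\kappa)$.

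The system is invariant under complex conjugation, so the real part of $\theta$ is also a solution. For real $\theta$, the system is equivalent to the rational linear system obtained by writing $\nabla G_\theta(\pi)=y$ in a basis of $\Rat(\alpha)$. So we may take $\theta$ rational. Now $\nabla\Phi_\theta(\pi)$ is a multiple of $\mathbf 1$. Euler's identity gives $3G_\theta(\pi)=\langle\pi,y\rangle=3\sum\pi_a^2+3\beta$, i.e., $\Phi_\theta(\pi)=\beta$.
\end{proof}

We will force optimal distributions for $\QQ^*$ to use only constant functions by means of random tournaments. Let $\tau_+$ and $\tau_-$ be the involutions $ij\leftrightarrow ik$ and $ik\leftrightarrow jk$ on the colors of $\SS$. Given a tournament on $[B]$, define graphs $\Gamma_+$ and $\Gamma_-$ on the functions from the colors of $\SS$ to $[B]$. Functions $f$ and $g$ are adjacent in $\Gamma_\pm$ if $f_\gamma$ beats $g_{\tau_\pm\gamma}$ for all $\gamma$, or $g_{\tau_\pm\gamma}$ beats $f_\gamma$ for all $\gamma$. These graphs have no loops.

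\begin{lemma}
\label{lm:rigid}
A clique of $\Gamma_\pm$ has at most two vertices with a given value in a given coordinate. For every sufficiently large $B$, there is a tournament on $[B]$ such that every clique of $\Gamma_+$ or $\Gamma_-$ containing a non-constant function has fewer than $0.9B$ vertices.
\end{lemma}

\begin{proof}
Let $\tau=\tau_\pm$. If $f$ and $g$ are adjacent and $f_\gamma=g_\gamma=x$, then $x$ beats exactly one of $f_{\tau\gamma}$ and $g_{\tau\gamma}$. This implies the first statement. It follows that a clique with $73h$ non-constant functions contains $h$ of them with pairwise disjoint images.

Take a random tournament and $h=\lceil20\log_2B\rceil$. Among $h$ non-constant functions with disjoint images, each pair is adjacent with probability at most $1/2$, independently of the other pairs. As $B^{6h}2^{-\binom h2}\to0$, with high probability no clique has $73h$ non-constant functions. By the Chernoff Bound, with high probability any two vertices of the tournament have at most $0.6B$ common in-neighbors and common out-neighbors in total. In that case, a non-constant function is adjacent to at most $0.6B$ constant ones. Finally, $0.6B+73h<0.9B$.
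\end{proof}

We now define the palettes. As in~\cite{LiLP26,LiuP26}, they have many levels, which act as the digits of the Lagrangian. Let $N$ be a sufficiently large absolute constant. A \emph{tower} is specified by integers $M\ge N^7$, $n\ge1$, $k\ge2$ and $\ell\ge k+2$, and by digits described below. Set
\[t_1=M,\qquad t_j=(N+j)^2\quad(2\le j<\ell),\qquad t_\ell=t_{\ell-1}+1,\]
and let $T_j=t_1\cdots t_j$ and $D_j=(N+j)^5$. The \emph{digits} are integers $d_j(a,b)\in[D_j,2D_j]$ for $1\le j<\ell$ and $a,b\in[n]$. For $j<k$, they do not depend on $a$ and $b$, and we write $d_j$.

A \emph{$j$-arc} is an arc $[i/T_j,(i+1)/T_j)$ of $\RR/\mathbb Z$ with $i\in\mathbb Z$. A color of the tower consists of a \emph{side} $X\in\{1,2,3\}$, an $\ell$-arc and a \emph{type} $a\in[n]$. A \emph{cell of level $j$} is the set of all colors with a given side, with the arc inside a given $j$-arc and, if $j\ge k$, with a given type. Thus the cells of level $0$ are the sides, and the cells of level $\ell$ are single colors. A cell of level $j<\ell$ splits into $B_j$ \emph{children} of level $j+1$, where $B_{k-1}=nt_k$ and $B_j=t_{j+1}$ otherwise. Fix a tournament from Lemma~\ref{lm:rigid} on the children of each cell.

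To each cell $v$ we assign a set $Z(v)$ of colors. If $v$ is a side, then $Z(v)$ is the union of the other two sides. If $v$ has level $\ell$, then $Z(v)=\emptyset$. Otherwise, let $v$ have level $j$, side $X$, $j$-arc $I$ and type $a$ (arbitrary if $j<k$). Then $Z(v)$ contains, for each $b\in[n]$, the colors of side $X+1$ (modulo $3$) and type $b$ in the $d_j(a,b)$ consecutive $j$-arcs starting with $I$. Note that $Z(v)$ is a union of cells of the same level as $v$, and that $Z(c)\subseteq Z(v)$ for every child $c$ of $v$.

The tower $\QQ$ has two kinds of feasible triples. The first are all triples with sides $1,2,3$ in this order. For the second, let $x$ and $y$ lie in distinct children of a cell $v$, with the child of $x$ beating the child of $y$, and let $z\in Z(v)$. We include $(x,y,z)$ if the side of $z$ is larger than that of $v$, and $(z,x,y)$ if it is smaller. Denote the corresponding parts of $Z(v)$ by $Z_+(v)$ and $Z_-(v)$. Writing $p(\cdot)$ for the total weight of a set, we have
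\begin{equation}
\label{eq:F}
F_\QQ(p)=p(1)p(2)p(3)+\frac12\sum_vp(Z(v))\Bigl(p(v)^2-\sum_{c\text{ child of }v}p(c)^2\Bigr),
\end{equation}
where the first term is the product of the weights of the sides.

Let $u_j$ be the weight of a cell of level $j$ in the uniform distribution. A distribution is \emph{balanced} if, for all $j$, every cell of level $j$ has weight in $[u_j/2,2u_j]$. Let $w_0=1$ and $w_j=D_j/T_j$ for $j\ge1$, so $w_{j+1}=O(w_j/N)$. If the cells of level $j<\ell$ have weights in $[u_j/2,2u_j]$, then $p(Z(v))=\Theta(w_j)$ for each of them.

\begin{lemma}
\label{lm:pure}
If $\QQ$ is a tower, then every maximizer of $F_{\QQ^*}$ is supported on constant functions and is balanced. In particular, $L(\QQ^*)=L(\QQ)$.
\end{lemma}

\begin{proof}
Let $p$ be a maximizer. The uniform distribution on $\QQ$ shows that
\begin{equation}
\label{eq:low}
F_{\QQ^*}(p)\ge4/27-1/(9M).
\end{equation}
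A color of $\QQ^*$ \emph{lies in} a set if all its coordinates do, and $p(v)$ denotes the weight of the colors lying in $v$. We show by induction on $j$ that every color in the support lies in a cell of level $j$, and that these cells have weights in $[u_j/2,2u_j]$. More precisely, the sides have weights $(1+O(1/N))/3$, and the step from $j$ to $j+1$ changes the ratio to the uniform weight by a factor $1+O(\eta_j)$. Here $\eta_0=1/N$ and $\eta_j=1/t_{j+1}$ for $j\ge1$. This suffices because $\sum\eta_j=O(1/N)$.

\emph{Level $0$.} Let $\varphi(f)$ and $\psi(f)$ be the smallest and the largest side of a coordinate of $f$. Along a triple of $\QQ$, the sides are non-decreasing and not all equal. Hence the same holds for $\varphi$ and for $\psi$ along a triple of $\QQ^*$. No colors $x,y$ of $\QQ$, equal or not, appear in both orders in the first two positions of feasible triples. Comparing the sheets $(f_{ij},g_{ik},\cdot)$ and $(g_{ik},f_{ij},\cdot)$ shows the same for $\QQ^*$. The last two positions behave analogously. Thus every feasible triple of $\QQ^*$ has distinct colors, and any three colors form at most one feasible triple.

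If $(x_1,x_2,x_3)$ is the law of $\varphi$ or of $\psi$, it follows that
\[F_{\QQ^*}(p)\le\frac16\Bigl(1-\sum x_i^3\Bigr)\le\frac4{27}-\frac19\sum\Bigl(x_i-\frac13\Bigr)^2.\]
By~\eqref{eq:low}, both laws are within $O(1/N)$ of the uniform one. So the expectation of $\psi-\varphi$ is $O(1/N)$, and $p(X)=1/3+O(1/N)$ for each side $X$. Suppose that $f$ has coordinates on two sides $X$ and $Y$. Then $f$ forms no feasible triple with two colors that both lie in $X$ or both lie in $Y$. Hence
\[\partial_fF_{\QQ^*}(p)\le\tfrac12\bigl(1-p(X)^2-p(Y)^2\bigr)=\tfrac7{18}+O(1/N)<3L(\QQ^*),\]
and $f$ is not in the support.

\emph{Setting up the step.} Assume the statement for $j<\ell$, and write $B=B_j$ and $\eta=\eta_j$. We only consider colors that lie in cells of level $j$. Let $f$ and $g$ lie in a cell $v$ of level $j$. Call them \emph{$\pm$-adjacent} if replacing their coordinates with the children of $v$ containing them gives adjacent vertices of $\Gamma_\pm$. Let $\nu_\pm(f)$ be the fraction of $p(v)$ formed by the colors not $\pm$-adjacent to $f$, and let
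\[\nu(f)=\frac{p(Z_+(v))\nu_+(f)+p(Z_-(v))\nu_-(f)}{p(Z(v))}.\]
Note that $\nu_\pm(f)=O(\nu(f))$ whenever $Z_\pm(v)\ne\emptyset$. Let $\nu^*$ be the maximum of $\nu$ on the whole support.

Call a feasible triple \emph{deep} if one of its sheets has two colors in the same cell of level $j+1$. For three colors lying in distinct cells of level $j$, feasibility depends only on these cells. If $f$ and $g$ lie in $v$, then a third color of a feasible triple must lie in $Z_+(v)$ or $Z_-(v)$. For $h$ in $Z_\pm(v)$, the three colors form a feasible triple that is not deep exactly when $f$ and $g$ are $\pm$-adjacent. They can form a deep triple only when they are not $\pm$-adjacent. Therefore, for every $f$ lying in $v$,
\begin{equation}
\label{eq:link}
\partial_fF_{\QQ^*}(p)=A(v)-p(Z(v))\,p(v)\,\nu(f)+E(f),
\end{equation}
where $A(v)$ depends only on $v$, and $E(f)\ge0$ is the contribution of deep triples.

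\emph{Deep triples.} Let $\mu$ be the largest weight of a set of the following form: all colors on a given side with a given coordinate in a given union of $2D_{j+1}$ consecutive $(j+1)$-arcs. We claim that $\mu=O(\eta w_j)$. For $j\ge1$, such a union meets $O(D_j/t_{j+1})$ of the $j$-arcs, and the claim follows by induction.

For $j=0$, no deep triple has two colors on side $X$ and the third on side $X-1$. Let $W_X$ be the weight of the ordered pairs on side $X$ that are not adjacent for the sign corresponding to side $X-1$. Then $F_{\QQ^*}(p)\le4/27-\frac12\sum_Xp(X-1)W_X$, so $W_X=O(1/M)$ by~\eqref{eq:low}. By Lemma~\ref{lm:rigid}, a set from the definition of $\mu$ has clique number at most $4D_1$. The Motzkin--Straus Theorem gives $\mu^2=O(D_1/M)=O(1/N^2)$, as claimed.

Now let $f$ be in the support. In a deep triple, some sheet has two colors in a cell $c$ of level $j+1$ and the third in $Z(c)$. There is a bounded number of choices for this sheet and for the position of $f$. If $f$ is one of the two colors on the same side, then the other ranges over weight $O(u_j\nu^*)$ and the third color over weight at most $\mu$. If $f$ is the third color, then one of the other two ranges over weight at most $\mu$ and, given it, the remaining one over weight $O(u_j\nu^*)$. Hence
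\begin{equation}
\label{eq:deep}
E(f)=O(\eta\nu^*)\,p(Z(v))\,p(v).
\end{equation}

\emph{Completing the step.} Let $\bar\nu(v)$ be the $p$-weighted average of $\nu$ in $v$. Redistribute $p(v)$ equally among $B$ constant functions, one in each child of $v$. The weight of the triples that are not deep changes by $\frac12p(Z(v))p(v)^2(\bar\nu(v)-1/B)$. By~\eqref{eq:deep}, the weight of the deep triples decreases by at most $O(\eta\nu^*)p(Z(v))p(v)^2$. As $p$ is optimal, $\bar\nu(v)\le1/B+O(\eta\nu^*)$.

The derivatives~\eqref{eq:link} are equal on the support, so $\nu(f)=\bar\nu(v)+O(\eta\nu^*)$ for every $f$ in the support lying in $v$. Applying this to a color attaining $\nu^*$ gives
\begin{equation}
\label{eq:nu}
\nu^*\le(1+O(\eta))/B.
\end{equation}

Suppose that a color $f$ in the support lies in $v$ but in no child of $v$. For each sign with $Z_\pm(v)\ne\emptyset$, the $\pm$-neighbors of $f$ carry a $1-O(1/B)$ fraction of $p(v)$. By Lemma~\ref{lm:rigid}, their clique number is less than $0.9B$. The Motzkin--Straus Theorem then gives $\bar\nu(v)\ge1.1/B$, which contradicts~\eqref{eq:nu}. So every color in the support lies in a cell of level $j+1$.

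It follows that $\nu(f)=p(c)/p(v)$ for every $f$ lying in a child $c$ of $v$. Thus $p(c)/p(v)\le(1+O(\eta))/B$ by~\eqref{eq:nu}. The derivative at a constant function in $c$ is at most the derivative at a color of the support in the heaviest child. By~\eqref{eq:link}--\eqref{eq:nu}, this gives $p(c)/p(v)\ge(1-O(\eta))/B$. The induction is complete, and the case $j=\ell$ is the statement of the lemma.
\end{proof}

\begin{lemma}
\label{lm:concave}
If $\QQ$ is a tower, then $F_\QQ$ is concave on the convex set of balanced distributions.
\end{lemma}

\begin{proof}
For a cell $c$ with parent $v$, let $y_c(p)=p(Z(v))-p(Z(c))$. By~\eqref{eq:F},
\[F_\QQ(p)=\frac16\Bigl(1-\sum_Xp(X)^3\Bigr)-\frac12\sum_cp(c)^2y_c(p).\]
The second derivative in a direction $\xi$ with sum zero is
\[-\sum_Xp(X)\xi(X)^2-\sum_c\xi(c)^2y_c(p)-2\sum_cp(c)\xi(c)y_c(\xi).\]
Let $E_j$ be the sum of $\xi(v)^2$ over the cells of level $j$. At a balanced $p$, the first two sums together are $\Omega(E_0+\sum_{j\ge1}w_{j-1}E_j)$.

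Among the cells of level $j$, each $Z(v)$ contains at most $w_j/u_j$ cells, and each cell is contained in at most $w_j/u_j$ sets $Z(v)$. So $\sum_v\xi(Z(v))^2\le(w_j/u_j)^2E_j$. By the Cauchy--Schwarz inequality and $u_j=u_{j-1}/B_{j-1}$, the cells of level $j$ contribute to the last sum at most
\[O\Bigl(w_jE_j+w_{j-1}\sqrt{E_jE_{j-1}/B_{j-1}}\Bigr)=O\bigl(w_{j-1}(E_j+E_{j-1})/N\bigr)\]
in absolute value. For large $N$, the first two sums dominate.
\end{proof}

We are ready to determine the densities in an interval.

\begin{theorem}
\label{thm:interval}
There is $\delta>0$ such that the following are equivalent for every $\alpha\in[4/27-\delta,4/27)$:
\begin{enumerate}
\item $\alpha$ is the uniform Tur\'an density of a single hypergraph,
\item $\alpha$ is the uniform Tur\'an density of a (possibly infinite) family,
\item $\alpha$ is the Lagrangian of a palette,
\item $\alpha$ is algebraic and larger than all its other real conjugates.
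\end{enumerate}
\end{theorem}

\begin{proof}
Each of the first three statements implies the next: trivially, by Theorem~\ref{thm:attain}, and by Lemma~\ref{lm:dominant}, respectively. Set $\delta=1/(18N^7)$, let $\alpha$ be a dominant number in the interval, and take $n$ from Lemma~\ref{lm:algebraic}. By Corollary~\ref{cor:values} and Lemma~\ref{lm:pure}, it suffices to find a tower with Lagrangian $\alpha$.

For a distribution $\pi$ on $[n]$, let $p_\pi$ choose the side and the arc uniformly and the type according to $\pi$, independently. Let $s_j=(t_{j+1}-1)/(18T_jT_{j+1})$. From~\eqref{eq:F},
\begin{equation}
\label{eq:value}
F_\QQ(p_\pi)=q-\kappa_0\sum_a\pi_a^2+\sum_{a,b}c_{ab}\pi_a^2\pi_b,
\end{equation}
where
\[q=\frac4{27}-\frac1{9M}+\sum_{j=1}^{k-2}d_js_j+\frac{d_{k-1}}{18T_{k-1}^2},\qquad
\kappa_0=\frac{d_{k-1}}{18T_{k-1}T_k},\qquad c_{ab}=\sum_{j=k}^{\ell-1}d_j(a,b)s_j.\]
Every color of type $b$ lies in $Z(v)$ for exactly $d_j(a,b)$ cells $v$ of level $j\ge k$ and type $a$. Similarly, it lies in $Z(v)$ for exactly $d_j$ cells of level $j$, where $1\le j<k$. Hence the partial derivatives of $F_\QQ$ at $p_\pi$ depend only on the type. Suppose that $\pi$ is a critical point of~\eqref{eq:value} on $\sum\pi_a=1$ and that all $\pi_a$ are in $[1/(2n),2/n]$. Then $p_\pi$ is balanced and all partial derivatives are equal. By Lemmas~\ref{lm:pure} and~\ref{lm:concave}, $L(\QQ)=F_\QQ(p_\pi)$.

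We choose the digits greedily. Since $s_j/s_{j+1}=(1+O(1/N))t_{j+1}^2$, we have $s_j=O(D_{j+1}s_{j+1}/N)$ and $D_{j+1}s_{j+1}=O(D_js_j/N)$. This gives the following rule.
\begin{itemize}
\item[$(*)$] If $\rho/(D_js_j)\in[1.3,1.7]$, then there is an integer $d\in[D_j,2D_j]$ such that $(\rho-ds_j)/(D_{j+1}s_{j+1})\in[1.4,1.6]$.
\end{itemize}

Let $M_0=1/(9(4/27-\alpha))\ge2N^7$ and $\rho=\alpha-4/27+1/(9M)$. Then $\rho/s_1=(2M-2M^2/M_0)\,t_2/(t_2-1)$. On $[M_0/2,M_0]$, the function $2M-2M^2/M_0$ decreases from $M_0/2$ to $0$ with slope at most $2$ in absolute value. So some integer $M\ge N^7$ satisfies $\rho/(D_1s_1)\in[1.4,1.6]$.

Fix this $M$, let $k$ be large in terms of $\alpha$, and choose $d_1,\ldots,d_{k-2}$ by applying $(*)$ to $\rho$ and the successive remainders. The coefficient of $d_{k-1}$ in $q-\kappa_0/n$ is $(1+O(1/N))s_{k-1}$, which is $o(D_ks_k/n)$ as $k\to\infty$. Hence we can choose $d_{k-1}\in[D_{k-1},2D_{k-1}]$ so that
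\[\alpha=q-(\kappa_0-c_0)/n\qquad\mbox{for a real $c_0$ with}\quad c_0/(D_ks_k)\in[1.45,1.55].\]
Replace $c_0$ with a sufficiently close rational number and set $\kappa=\kappa_0-c_0$. Then $|(q-\alpha)/\kappa-1/n|\le\sqrt\kappa$. Moreover, $D_ks_k=\Theta(\kappa/t_k)$, and $\kappa$ tends to zero faster than any power of $1/k$.

Take $\theta$ and $\pi$ from Lemma~\ref{lm:algebraic}, and set $c_{ab}=c_0+\kappa\theta_{ab}$. For large $k$, these rational numbers satisfy $c_{ab}/(D_ks_k)\in[1.3,1.7]$, and all $\pi_a$ are in $[1/(2n),2/n]$. With these coefficients, \eqref{eq:value} equals $q+\kappa\Phi_\theta$ on $\sum\pi_a=1$. So $\pi$ is a critical point with value $\alpha$.

It remains to expand each $c_{ab}$ into digits. Every positive integer divides $T_j$ for large $j$, so we can choose $\ell\ge k+2$ such that all $c_{ab}T_{\ell-2}$ are integers. Choose $d_k(a,b),\ldots,d_{\ell-2}(a,b)$ by $(*)$. The remainder is an integer multiple of $1/(18T_{\ell-2}T_{\ell-1})$. As $t_\ell-1=t_{\ell-1}$, we have $s_{\ell-1}=1/(18T_{\ell-2}T_{\ell-1}t_\ell)$. Hence the remainder equals $d_{\ell-1}(a,b)s_{\ell-1}$ for an integer $d_{\ell-1}(a,b)\in[D_{\ell-1},2D_{\ell-1}]$. The resulting tower has Lagrangian $\alpha$.
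\end{proof}

\section{Conclusion}
\label{sec:concl}

The partition in Theorem~\ref{thm:infinite} must be finite; it is not enough to check singletons as in Theorem~\ref{thm:KKLT}. Let $\PP_n$ have the triples $(i,\beta,i+1)$, $i\in\mathbb Z_n$, and let $\FF$ consist of all $\PP_n$ with odd $n\ge3$. We have $\PP_n\times\SS\to\Pi(\{\PP_n\})$. Stepping from left colors to right colors, $\PP_n\times\SS$ has a closed walk of odd length $3n$, so $\Pi(\{\PP_n\})\not\Rightarrow\PP_2$. However, a $\PP_n$-coloring of a fixed hypergraph misses a color of $\mathbb Z_n$ when $n$ is large, and it then yields a $\PP_2$-coloring.

The range of $d$ in Theorem~\ref{thm:density} cannot be extended. The tight cycle of length five has uniform Tur\'an density $4/27$~\cite{BucCKMM23}. It is not $\SS$-colorable, since an $\SS$-coloring would label its vertices with period three. On the other hand, $L(\SS^*)=1$, because the identity function forms a feasible triple with itself.

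Two questions remain open. First, we do not know whether the bound of Theorem~\ref{thm:finite} is close to optimal for $r\ge2$. Second, we have shown that every Lagrangian of a palette is the uniform Tur\'an density of a single hypergraph only within one interval. On $[0,4/27)$, Corollary~\ref{cor:values} reduces this to a question about finite palettes: is every Lagrangian below $4/27$ of the form $L(\QQ^*)$?

\end{document}
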